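# Generic automorphisms without stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baldwin and Shelah characterized the stable theories $T$ for which the theory of models of $T$ with an automorphism has a model companion $TA$. It has been conjectured that $TA$ never exists for unstable $T$. We give a characterization valid for all $T$, and we refute the conjecture: $TA$ exists for infinite-dimensional symplectic spaces over any finite field. We also construct a theory for which $TA$ exists although it has $\mathrm{TP}_2$ and, for every $n$, $\mathrm{SOP}_n$ and $\mathrm{IP}_n$. On the other hand, $TA$ does not exist if a single formula has an infinite chain and no cycles.

## 1. Introduction

Throughout, $T$ is a complete and model complete $L$-theory. Any complete theory becomes model complete after adding a predicate for each formula, as in [BS]. Let $L_\sigma=L\cup\{\sigma\}$ and $T_\sigma=T\cup\{\sigma\text{ is an automorphism}\}$. The model companion of $T_\sigma$, if it exists, is denoted $TA$. Since $T_\sigma$ is inductive, $TA$ exists exactly when the existentially closed (e.c.) models of $T_\sigma$ form an elementary class.

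### Previous results

* Baldwin and Shelah [BS] proved that, for **stable** $T$, $TA$ exists if and only if $T$ admits no obstructions in their sense.
* Kikyo [K] proved that $TA$ does not exist if $T$ is unstable and either $T$ is NIP or $T_\sigma$ has amalgamation.
* Kikyo and Shelah [KS] proved that $TA$ does not exist if $T$ has the strict order property.
* Beyarslan and Kowalski [BK1, BK2] recently proved non-existence for all completions of ACFA and for various theories of PAC fields.

These results support the conjecture that *$TA$ does not exist for any unstable $T$*. It is stated as open in [BK1, Introduction], where it is traced to a survey of Kikyo. If it were true, the Baldwin–Shelah theorem would settle the existence problem for all theories.

### New results

We first remove stability from the characterization. Work in a monster model of $T$, with finite tuples, and write $\equiv$ for equality of types over $\emptyset$. For an $L$-formula $\psi(x,x',z)$ with $|x|=|x'|$ and a finite set $\Delta$ of $L$-formulas $\theta(x,y)$, put

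$$\mathrm{Sep}_{\psi,\Delta}(y,y',z):=\forall x\,x'\Big[\psi(x,x',z)\to\bigvee_{\theta\in\Delta}\neg\big(\theta(x,y)\leftrightarrow\theta(x',y')\big)\Big].$$

A *$(\psi,\Delta)$-barrier* is a triple $(a,c,c')$ with $c\equiv c'$ such that:

1. there are no $b,b'$ with $bc\equiv b'c'$ and $\psi(b,b',a)$;
2. there are no $d,d'$ with $dc\equiv d'c'$ and $\mathrm{Sep}_{\psi,\Delta}(d,d',a)$.

Say that $T$ *admits barriers* if, for some $\psi$, there is a $(\psi,\Delta)$-barrier for every finite $\Delta$. This is a condition on $T$ alone.

**Theorem A.** *For arbitrary $T$, $TA$ exists if and only if $T$ does not admit barriers. In that case, choose for each $\psi$ a finite $\Delta$ with no $(\psi,\Delta)$-barrier. Then $TA$ is axiomatized by $T_\sigma$ and the sentences*

$$\forall z\,\big[\exists x\,\psi(x,\sigma x,z)\ \vee\ \exists y\,\mathrm{Sep}_{\psi,\Delta}(y,\sigma y,z)\big].\tag{1}$$

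An *infinite chain* for $\varphi(x,y)$ is a sequence $(a_i)_{i<\omega}$ with $\varphi(a_i,a_j)$ for $i<j$. A *cycle of length $n\ge1$* is a solution of $\varphi(x_0,x_1)\wedge\dots\wedge\varphi(x_{n-1},x_0)$. For $n\ge3$, a theory has $\mathrm{SOP}_n$ if some formula has an infinite chain and no cycle of length $n$ [S].

**Theorem B.** *If some formula, possibly with parameters, has an infinite chain and no cycles, then $TA$ does not exist.*

This hypothesis is known as the fully finite strong order property (see [CT]). The Kikyo–Shelah theorem is the case where the formula is transitive.

Theorem A is proved by a short compactness argument in the style of Robinson's test, and Theorem B follows quickly from it. Our main results are the next two, which show that $TA$ exists far outside the stable theories.

**Theorem C.** *Let $F$ be a finite field, and let $T$ be the theory of infinite-dimensional $F$-vector spaces with a nondegenerate alternating form. Then $TA$ exists.*

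This $T$ is unstable, so **the conjecture is false**, even for $\aleph_0$-categorical supersimple theories of rank one.

**Theorem D.** *There is a complete countable theory $T$ with quantifier elimination such that $TA$ exists and:*

1. *some partial type $p(x,y)$ in two single variables has an infinite chain and no cycles, so that $T$ has $\mathrm{SOP}_n$ for all $n\geq 3$;*
2. *$T$ has $\mathrm{TP}_2$, and has the $k$-independence property $\mathrm{IP}_k$ for every $k\ge 1$.*

Thus Theorem B is sharp in two ways. "Formula" cannot be replaced by "partial type", and "no cycles" cannot be replaced by "no cycles of length at most $n$" for any $n$.

Sections 2, 3 and 4 are independent of one another.

## 2. Proofs of Theorems A and B

By naming subterms, every existential $L_\sigma$-formula is equivalent to one of the form $\exists x\,\psi(x,\sigma x,z)$ with $\psi\in L$. Conversely, all such formulas are existential modulo $T_\sigma$, because $T$ is model complete.

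**Lemma 2.1.** *For $(M,\sigma)\models T_\sigma$ and $a\in M$, the following are equivalent.*

(a) *$\psi(x,\sigma x,a)$ has no solution in any model of $T_\sigma$ extending $(M,\sigma)$.*

(b) *For some finite $\Delta$ and some $c\in M$, $\mathrm{Sep}_{\psi,\Delta}(c,\sigma c,a)$ holds.*

(c) *For some $c\in M$, there are no $b,b'$ in the monster model with $bc\equiv b'\sigma(c)$ and $\psi(b,b',a)$.*

*Proof.* Suppose $(b,b')$ realizes

$$\{\psi(x,x',a)\}\cup\{\theta(x,m)\leftrightarrow\theta(x',\sigma m):\theta\in L,\ m\in M\}.$$

Then $\sigma\cup\{b\mapsto b'\}$ is elementary, so it extends to an automorphism of an elementary extension of $M$. Hence (a) makes this set inconsistent, and compactness gives (b). The implications (b)⇒(c)⇒(a) are immediate. ∎

*Proof of Theorem A.* Suppose $T$ does not admit barriers, and choose the sets $\Delta$ as in the statement. The second disjunct of (1) prevents the first from holding in any extension. So every model of $T_\sigma$ satisfying all the sentences (1) is e.c.

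Now let $(M,\sigma)$ be e.c., and suppose both disjuncts fail at $a$. Apply Lemma 2.1 to $\psi$ and to $\mathrm{Sep}_{\psi,\Delta}$, and let $c$ be the concatenation of the two tuples given by (c). Then $(a,c,\sigma c)$ is a $(\psi,\Delta)$-barrier, a contradiction. So the stated axioms define the class of e.c. models.

Conversely, suppose $TA$ exists, and fix $\psi$. By Lemma 2.1, in a model of $TA$ every tuple satisfies either $\exists x\,\psi(x,\sigma x,z)$ or $\exists y\,\mathrm{Sep}_{\psi,\Delta}(y,\sigma y,z)$ for some $\Delta$. By compactness finitely many $\Delta$ suffice. Taking their union, with disjoint $y$-variables, we get one $\Delta$ for which $TA$ proves (1).

Suppose $(a,c,c')$ were a $(\psi,\Delta)$-barrier. Extend $c\mapsto c'$ to an automorphism of a model containing $a$, and embed the result in a model of $TA$. Both disjuncts of (1) fail there at $a$, a contradiction. ∎

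*Proof of Theorem B.* Write $x\to y$ for the given formula, and suppose $TA$ exists. Choose a chain $(a_i)_{i\in\mathbb Z}$ indiscernible over the parameters. There is a model of $TA$ in which $\sigma$ fixes the parameters and $\sigma a_i=a_{i+1}$. Adapting the formula used in [KS], let

$$\psi(x,x';u,v):=(u\to x)\wedge(x'\to x)\wedge(x\to v).$$

Take $\Delta$ as in (1), an integer $m>2^{|\Delta|}$, and $N=2m+1$. A solution $b$ of $\psi(x,\sigma x;a_0,a_N)$ would give a cycle

$$a_N\to\sigma^Nb\to\sigma^{N-1}b\to\dots\to b\to a_N .$$

So there is $d$ with $\mathrm{Sep}_{\psi,\Delta}(d,\sigma d;a_0,a_N)$.

Two of $a_2,a_4,\dots,a_{2m}$, say $a_i$ and $a_j$ with $i<j$, agree on all $\theta(x,d)$ with $\theta\in\Delta$. Then $\theta(a_j,d)\leftrightarrow\theta(a_{i+1},\sigma d)$ for all $\theta\in\Delta$. But $\psi(a_j,a_{i+1};a_0,a_N)$ holds, since $0<i+1<j<N$. This contradicts the choice of $d$. ∎

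## 3. Symplectic spaces: proof of Theorem C

Use the language of $F$-vector spaces with predicates $B(x,y)=\lambda$ for $\lambda\in F$. We recall some standard facts (see [CH]). The theory $T$ is that of the Fraïssé limit of the finite alternating spaces. It is complete and $\aleph_0$-categorical, has quantifier elimination, and is supersimple of rank one. Every alternating space embeds in a model of $T$. The formula $B(x,y)=0$ shatters any linearly independent set, so $T$ is unstable.

A *$\sigma$-space* is an $F$-space with an alternating form, possibly degenerate, and a bijective linear isometry $\sigma$. By quantifier elimination, every $\sigma$-space embeds in a model of $T_\sigma$. We regard a $\sigma$-space as a module over the principal ideal domain $R=F[t,t^{-1}]$, with $t$ acting as $\sigma$.

A *system* $\varepsilon(x,z)$ is a finite conjunction of conditions $u=0$, $u\ne0$ and $B(u,u')=\lambda$, where $u,u'$ are $R$-linear forms in $x,z$. In $\sigma$-spaces, each system is equivalent to a quantifier-free $L_\sigma$-formula, and each such formula is equivalent to a finite disjunction of systems.

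**Proposition 3.1.** *For every system $\varepsilon(x,z)$ there is an $L_\sigma$-formula $\delta_\varepsilon(z)$ with the following property. For every $\sigma$-space $V$ and tuple $a\in V$, we have $V\models\delta_\varepsilon(a)$ if and only if $\varepsilon(x,a)$ has a solution in some $\sigma$-space extending $V$.*

Theorem C follows, since the e.c. models of $T_\sigma$ are then exactly the models satisfying all sentences $\forall z(\delta_\varepsilon(z)\to\exists x\,\varepsilon(x,z))$.

*Proof.* **Step 1: the underlying module.** Put the linear equations of $\varepsilon$ in Smith normal form, using row operations and an invertible $R$-linear change of the unknowns. Equations involving only $z$ go directly into $\delta_\varepsilon$. An unknown whose diagonal coefficient is a unit is eliminated by substitution. We are left with unknowns $x_1,\dots,x_m,y_1,\dots,y_q$ and equations

$$p_ix_i=b_i(z)\qquad(1\le i\le m).$$

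Here $b_i$ is an $R$-linear form, and we may take $p_i\in F[t]$ monic of degree $n_i\ge1$ with $p_i(0)\ne0$.

Let $V'$ be the $R$-module obtained from $V$ by adjoining generators $x_i,y_j$ subject only to $p_ix_i=b_i(a)$. Since $p_i\neq0$, $V$ embeds in $V'$, with quotient $\bigoplus_iR/(p_i)\oplus R^q$. So as an $F$-space

$$V'=V\oplus E\oplus Y,$$

where $E$ has basis $\{t^kx_i:0\le k<n_i\}$ and $Y$ has basis $\{t^ky_j:k\in\mathbb Z\}$. Both $V\oplus E$ and $Y$ are submodules.

By division with remainder by the $p_i$, every $R$-linear form $u$ in the generators and $a$ decomposes as $u_V(a)+u_E+u_Y$. The $R$-linear form $u_V$ and the vectors $u_E\in E$, $u_Y\in Y$ do not depend on $(V,a)$. In particular,

$$te=Ce+\beta(e)\qquad(e\in E),$$

where $C:E\to E$ is a fixed linear map, $\beta:E\to V$ is linear, and each $\beta(e)$ is a fixed $R$-linear form in $a$.

The system is solvable in an extension of $V$ if and only if $V'$ carries a $t$-invariant alternating form $B'$ extending $B$ that makes the generators a solution. One direction is trivial. For the other, a solution in an extension gives a module homomorphism from $V'$ to that extension, over $V$. Pull the form back along it. The prescribed values of the form then hold in $V'$, and so do the inequations, since an element with nonzero image is nonzero.

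An inequation $u\ne0$ holds in $V'$ if and only if $u_E+u_Y\ne0$ or $u_V(a)\ne0$. This is a first-order condition on $a$. It remains to express the existence of $B'$ with the prescribed values.

**Step 2: the invariant forms on $V'$.** Let $Y_0$ be the $F$-span of the $y_j$, and let $W=(E\oplus Y_0)\otimes_FV$. We identify $W$ with a finite power of $V$. An invariant alternating form $B'$ extending $B$ determines:

* an alternating form $\omega$ on $E$ and a bilinear map $\eta:Y_0\times E\to F$, by restriction;
* scalars $c_{ijk}=B'(y_i,t^ky_j)$, with $c_{ijk}=-c_{j,i,-k}$ and $c_{ii0}=0$;
* a linear functional $f:W\to F$, given by $f(e\otimes v)=B'(e,v)$.

Invariance on $V\oplus E$ says exactly that, for $e,e'\in E$ and $v\in V$,

$$f(e\otimes v-Ce\otimes\sigma v)=B(\beta(e),\sigma v),\tag{2}$$

$$\omega(e,e')=\omega(Ce,Ce')+f(Ce\otimes\beta(e'))-f(Ce'\otimes\beta(e))+B(\beta(e),\beta(e')).\tag{3}$$

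Conversely, any such data satisfying (2) and (3) come from a unique invariant alternating form. Its remaining values are given by $B'(t^ky_j,u)=B'(y_j,t^{-k}u)$ for $u\in V\oplus E$, and $B'(t^ky_i,t^ly_j)=c_{i,j,l-k}$.

**Step 3: eliminating $f$.** Consider the finitely many conditions (3), together with the conditions $B'(u,u')=\lambda$ from $\varepsilon$. By Steps 1 and 2, they are fixed linear equations in:

* the values of $\omega$ and $\eta$, and finitely many of the $c_{ijk}$;
* finitely many values of $B$ at $R$-linear forms in $a$;
* finitely many values $f(w_1),\dots,f(w_r)$, where the coordinates of each $w_l\in W$ are $R$-linear forms in $a$.

Since $F$ is finite, we can take a finite disjunction over the permitted choices of $\omega$, $\eta$, these $c_{ijk}$, and the values $\lambda_l=f(w_l)$. For each choice, the conditions just considered become quantifier-free conditions on $a$.

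Define linear maps $D:E\otimes V\to W$ and $h:E\otimes V\to F$ by

$$D(e\otimes v)=e\otimes v-Ce\otimes\sigma v,\qquad h(e\otimes v)=B(\beta(e),\sigma v).$$

They are definable in $V$, uniformly in $a$. What remains is the existence of a functional $f$ with $f\circ D=h$ and $f(w_l)=\lambda_l$ for all $l$. A functional on a subspace extends to the whole space. So $f$ exists if and only if

$$\forall\xi\in E\otimes V\ \bigwedge_{\mu\in F^r}\Big(D\xi+\sum_l\mu_lw_l=0\ \to\ h(\xi)+\sum_l\mu_l\lambda_l=0\Big).$$

This is first order, because $E\otimes V$ is a finite power of $V$. ∎

**Remark.** Kikyo's argument [K] rests on the fact that a fixed point cannot distinguish $a$ from $\sigma^Na$, and lets $N$ tend to infinity. For the form $B$, this fact has a witness of bounded size:

$$\sigma^Na-a=(\sigma-1)(a+\sigma a+\dots+\sigma^{N-1}a).$$

Such a witness survives in an ultraproduct.

## 4. Proof of Theorem D

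We build one countable structure $M$ with an automorphism $s$, and show that $\mathrm{Th}(M,s)$ is the model companion of $\mathrm{Th}(M)_\sigma$.

The language contains a permutation $S$. Points satisfying $\sigma v=Sv$ serve as codes, and truth predicates on the codes make $\mathrm{Th}(M,s)$ model complete. Three-colourings prevent other automorphisms from realizing configurations of codes that $s$ does not realize. Everything else is generic. The instability in (1) comes from bounded directed distances, in the spirit of Shelah's examples in [S].

### 4.1. The underlying set

By Higman, Neumann and Neumann [HNN], there is a countably infinite torsion-free group $\Gamma$ in which all non-identity elements are conjugate. Fix $s\in\Gamma\setminus\{1\}$. Let $G=\Gamma\times\langle S\rangle$, with $\langle S\rangle$ infinite cyclic. Call a $G$-orbit *free*, *static* or *twisted* if it is isomorphic to

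$$G,\qquad G/\langle s\rangle,\qquad G/\langle s^{-1}S\rangle,$$

respectively. Let $X$ consist of countably infinitely many orbits of each kind.

The following facts are immediate from the stabilizers. The permutation $S$ has no finite cycles on $X$. The group $\Gamma$ acts freely and transitively on each twisted orbit. A point $v$ lies in a twisted orbit if and only if $\gamma v=Sv$ for some $\gamma\in\Gamma$. This $\gamma$ is then unique; call it $s_v$. We have $s_{\gamma v}=\gamma s_v\gamma^{-1}$.

Index the twisted orbits by the elements $a\in X$. In the orbit indexed by $a$, choose $v_a$ with $sv_a=Sv_a$.

A *twist* of arity $r\geq1$ is a map on $r$-tuples of the form

$$g(w_1,\dots,w_r)=(S^{l_1}w_{\rho(1)},\dots,S^{l_r}w_{\rho(r)}),$$

with $l_j\in\mathbb Z$ and $\rho$ a permutation. Twists are bijections and commute with $\Gamma$.

### 4.2. The language

The language $L$ consists of $S$, $S^{-1}$ and symbols $R_0,R_1,\dots$, which we introduce and interpret on $X$ one at a time. Let $L_k=\{S,S^{-1}\}\cup\{R_j:j<k\}$, and let $M_k$ be the $L_k$-structure on $X$. At every stage $\Gamma$ will act by automorphisms. A symbol with finitely many values abbreviates a finite family of predicates partitioning the tuples.

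There are four kinds of symbol $R_k$.

**Decoding.** $R_0=\pi$ is a unary function. We prescribe $\pi(\gamma v_a)=\gamma a$.

**Distances.** For $n\ge3$, $d_n$ is binary with values in $\{1,\dots,n\}$. It need not be symmetric. Its axioms are

$$d_n(x,x)=n,\qquad d_n(x,z)\le d_n(x,y)+d_n(y,z).\tag{4}$$

**Truth predicates.** For a formula $\varphi(z_1,\dots,z_r)$ of $L_k\cup\{\sigma\}$ with $r\ge1$, the symbol $Q_\varphi$ is $r$-ary with values in $\{0,1\}$. On tuples of points from twisted orbits we prescribe

$$Q_\varphi(v_1,\dots,v_r)=1\iff(M_k,s_{v_1})\models\varphi(\pi v_1,\dots,\pi v_r).\tag{5}$$

**Colourings.** Let $\chi(w)$ be a quantifier-free $L_k$-formula and $g$ a twist of the same arity. Call $(\chi,g)$ *loopless* if there are no $w$ in $X$ and $\gamma\in\Gamma$ with $M_k\models\chi(w)$ and $\gamma w=gw$. For a loopless pair, $C_{\chi,g}$ has values in $\{0,1,2\}$ and the axiom

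$$\chi(w)\to C_{\chi,g}(w)\ne C_{\chi,g}(gw).\tag{6}$$

Both prescriptions are $\Gamma$-invariant. Neither the right side of (5) nor looplessness changes when later symbols are added. By the usual bookkeeping we arrange that $L$ contains every $d_n$, a symbol $Q_\varphi$ for every $L_\sigma$-formula $\varphi$, and a symbol $C_{\chi,g}$ for every loopless pair with $\chi\in L$.

Let $U$ be the theory consisting of (4), (6), the partition axioms, and the statement that $S$ is a permutation with inverse $S^{-1}$ and no finite cycles.

### 4.3. Generic interpretation

Let $Y$ be a set with a permutation $S$. An *entry* on $Y$ is a formal equation $R_j(w)=c$. Here $w$ is a tuple from $Y$, whose coordinates are the *arguments*, and $c$ is a possible value (a point of $Y$ if $R_j=\pi$). The equations $d_n(x,x)=n$ are always understood and are not counted as entries.

A *partial structure* is a set of entries giving at most one value to each $R_j(w)$. We identify a total structure with its set of entries. A partial structure *evaluates* a quantifier-free formula at a tuple if it contains all entries needed to compute the terms and atomic subformulas. It is *legal* if both of the following hold.

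* It has no *shortcut*. A shortcut is a sequence $x_0,\dots,x_m$, with $m\geq1$, such that for some $n$ the following values are all defined and
$$\sum_{j<m}d_n(x_j,x_{j+1})<d_n(x_0,x_m).$$
Necessarily $2\le m<n$, and consecutive points are distinct.
* Whenever $C_{\chi,g}(w)$ and $C_{\chi,g}(gw)$ are defined and equal, it evaluates $\chi(w)$ as false.

A set of entries of a model of $U$ is *closed* if it evaluates $\chi(w)$ whenever it contains an entry for $C_{\chi,g}(w)$. Closed sets are legal. Every finite set of entries of a model of $U$ lies in a finite closed set, because $\chi$ uses only symbols earlier than $C_{\chi,g}$.

A *request* $(Z,N,A)$ consists of:

* a $G$-set $Z$ disjoint from $X$, which is a finite union of free or static orbits;
* a set $N$ of entries on $X\sqcup Z$, which is a finite union of $\Gamma$-orbits, each entry having an argument in $Z$;
* a finite set $A\subseteq X$.

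Given a structure $M'$ on $X$ interpreting the symbols of $N$, the request is *legal* if $M'\cup N$ is a legal partial structure. A *solution* is a $G$-map $h:X\sqcup Z\to X$ that is the identity on $X$, is injective on $Z$, and satisfies $h(Z)\cap GA=\emptyset$ and $h(N)\subseteq M'$. A solution is injective on $Z\cup GA$. So by enlarging $A$ we can demand injectivity on any given finite set.

**Lemma 4.1.** *The symbols can be interpreted so that the resulting $L$-structure $M$ satisfies $U$ and the prescriptions, $\Gamma$ acts by automorphisms, and every legal request has a solution.*

*Proof.* We arrange this for each $M_k$. That suffices, since a request uses finitely many symbols. For $k=0$ there are no entries, and $X$ has infinitely many orbits of each kind.

Suppose $M_k$ has been built, and let $R=R_k$. A *condition* is a set $p$ of $R$-entries on $X$, consisting of the prescribed entries and finitely many further $\Gamma$-orbits of entries, such that $M_k\cup p$ is legal. The prescribed entries alone form a condition. We build an increasing sequence of conditions, performing tasks of two kinds.

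*Task 1: define a missing value $R(w)$.* We define $R$ on the orbit $\Gamma w$.

* For $\pi$, put $\pi(\gamma w)=\gamma w$.
* For $Q_\varphi$, use the value $0$.
* For $d_n$, let $\bar d(x,y)$ be the minimum of $n$ and the total lengths of all $p$-paths from $x$ to $y$ with at least one step. This function is $\Gamma$-invariant and satisfies the triangle inequality. Since $p$ has no shortcut, $\bar d$ extends $p$ and $\bar d(x,x)=n$. Use its value on $\Gamma w$.
* For $C_{\chi,g}$, suppose first that $gw\in\Gamma w$. Then $\Gamma w$ is invariant under $g^{\pm1}$, and $\chi$ is false on it by looplessness. Use the colour $0$. Otherwise, give $\Gamma w$ a colour different from the colours, if any, of $gw$ and $g^{-1}w$.

*Task 2: handle an $L_{k+1}$-request $(Z,N,A)$.* Write $N=N'\cup N''$, where $N''$ consists of the $R$-entries. Deleting $R$-entries from a legal partial $L_{k+1}$-structure preserves legality. So if $M_k\cup p\cup N$ is not legal, the request will not be legal over $M_{k+1}$, and we do nothing.

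Otherwise $M_k\cup N'$ is legal. Enlarge $A$ so that $GA$ contains every point of $X$ occurring in $N$ or in a non-prescribed entry of $p$. If $R=C_{\chi,g}$, also include the points of $X$ that occur in evaluating $\chi(w)$, for each $w$ such that $N''$ gives $w$ and $gw$ the same colour. Only finitely many orbits are involved.

By induction, $(Z,N',A)$ has a solution $h$. We check that $p\cup h(N'')$ is a condition.

Each entry of $h(N'')$ has an argument in $h(Z)$. No entry of $p$ does, because $h(Z)$ avoids $GA$ and the twisted orbits. Since $h$ is injective on $Z\cup GA$, there is no conflict of values, and any shortcut would pull back to one in $p\cup N''$.

For colours, note that $w$ and $gw$ meet the same $G$-orbits. So entries at $w$ and $gw$ are both in $p$ or both in $h(N'')$. In the second case they come from entries at some $w_0$ and $gw_0$. If the colours are equal, then $M_k\cup N'$ evaluates $\chi(w_0)$ as false, and $h$ carries this evaluation to $M_k$.

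So we may replace $p$ by $p\cup h(N'')$, and $h$ will solve the request.

Up to isomorphism over $X$ there are countably many requests. We can therefore perform all tasks, and the union of the conditions interprets $R$. ∎

Fix this $M$, and put $T=\mathrm{Th}(M)$ and $T^*=\mathrm{Th}(M,s)$. Then $U\subseteq T$ and $T_\sigma\subseteq T^*$.

### 4.4. A uniform extension lemma

The next lemma is used in two settings.

**(I)** The language is $L$, $K$ is a countable model of $U$, and $\Sigma$ is the trivial group.

**(II)** The language is $L_\sigma$, $K$ is a countable model of $U$ with an automorphism $\tau$, and $\Sigma=\langle s\rangle$, with $s$ acting on $K$ as $\tau$. In $M$, the symbol $\sigma$ is interpreted as $s$.

In both settings the subgroup $\Lambda=\Sigma\times\langle S\rangle$ of $G$ acts on $K$.

**Lemma 4.2.** *Let $D\subseteq K$, possibly empty, be closed under $\pi$ and $\Lambda$. Suppose $\Lambda$ acts freely on $K\setminus D$. Let $K\models\varphi(b,a)$, where $\varphi$ is quantifier-free and $a$ is a tuple from $D$. Then there are a tuple $a'$ from $D$ and a quantifier-free $\theta$ such that*

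$$K\models\theta(a,a')\qquad\text{and}\qquad M\models\forall y\,y'\,\big(\theta(y,y')\to\exists x\,\varphi(x,y)\big).$$

*Proof.* Suppose not. Enumerating the quantifier-free diagram of $D$, we obtain maps $\alpha_i:D\to X$ for $i<\omega$ such that:

* each quantifier-free formula true of a tuple from $D$ is true of its $\alpha_i$-image for all large $i$;
* $M\models\neg\exists x\,\varphi(x,\alpha_ia)$ for all $i$.

Take a finite closed set $E_0$ of entries of $K$ that evaluates $\varphi(b,a)$. Let $E_1\subseteq E_0$ consist of the entries with an argument outside $D$. Let $O$ be the union of the finitely many $\Lambda$-orbits in $K\setminus D$ that contain a point occurring in $b$ or $E_0$.

Write $O=\bigsqcup_j\Lambda o_j$, and enlarge it formally to a union of free $G$-orbits $Z=\bigsqcup_jGo_j$. If $\gamma\in\Gamma$ sends a point of $O$ into $O$, then $\gamma\in\Sigma$. Let $\iota_i:D\cup O\to X\sqcup Z$ be $\alpha_i$ on $D$ and the identity on $O$, and put

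$$N_i=\Gamma\cdot\iota_i(E_1).$$

On any fixed finite set, for large $i$, the map $\iota_i$ is injective and commutes with any fixed element of $\Lambda$. Also, any fixed entry of $K$ with all arguments in $D$ is sent to an entry of $M$ for large $i$.

For $o\in O$, let $E(o)$ be the set of entries in $\Sigma E_1$ that have $o$ as an argument. These entries are true in $K$, and there are finitely many because $\Sigma$ acts freely on $O$. We have:

$(*)$ *For each $o\in O$ and all large $i$, the entries of $N_i$ with $o$ as an argument are exactly those in $\iota_i(E(o))$.*

Indeed, for $e\in E_1$, the entry $\gamma\iota_i(e)$ has $o$ as an argument exactly when $\gamma o'=o$ for some argument $o'\in O$ of $e$. Then $\gamma\in\Sigma$, and the pair $(\gamma,e)$ lies in a finite set independent of $i$. For these pairs, $\gamma\iota_i(e)=\iota_i(\gamma e)$ when $i$ is large.

Let $O_0$ be the finite set of points of $O$ that are arguments of entries in $E_1$. Every argument in $Z$ of an entry of $N_i$ is a $\Gamma$-translate of a point of $O_0$. We show that $M\cup N_i$ is a legal partial structure for large $i$. It is $\Gamma$-invariant, so we may translate any supposed failure by $\Gamma$.

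*Uniqueness of values.* Suppose two entries of $N_i$ have the same symbol and arguments. Translate so that one argument is some $o\in O_0$. By $(*)$, both come from $E(o)$. By injectivity, their preimages have the same arguments in $K$, so they are the same entry.

*Colours.* Suppose $C_{\chi,g}(w)$ and $C_{\chi,g}(gw)$ are defined and equal, and $w$ has a coordinate in $Z$. Translate so that the entry at $w$ is the image of an entry of $E_1$, with argument tuple $w_0$. Then $gw=\iota_i(gw_0)$, and $gw_0$ has a coordinate in $O$. By $(*)$ and injectivity, the entry at $gw$ is the image of the entry of $K$ at $gw_0$. So (6) gives $K\models\neg\chi(w_0)$. The closed set $E_0$ evaluates $\chi(w_0)$, and $\iota_i$ carries this evaluation into $M\cup N_i$.

*Shortcuts.* Only finitely many $d_n$ occur in $E_1$; fix one. Suppose $x_0,\dots,x_m$ is a shortcut for $d_n$ with $m$ minimal. Arrange the indices $0,\dots,m$ in a cycle, closed by the edge $(x_0,x_m)$. Call $j$ *old* if $x_j\in X$. Not all indices are old, because $M$ satisfies (4).

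Suppose $j<l$ are old and not adjacent on this cycle. By minimality, $x_j,\dots,x_l$ is not a shortcut. Replacing it by the single step $(x_j,x_l)$, which is defined in $M$, therefore gives a shortcut with fewer steps. This is impossible. Hence any two old indices are adjacent. It follows that there are at most two old indices, the other indices form an arc, and at most one edge has two old ends.

Translate so that a point of the arc lies in $O_0$. Walk from it in both directions, applying $(*)$ at each step, until all edges with an end in $Z$ have been crossed. If $x_0=x_m$, crossing the closing edge requires nothing. Since $m<n$, this uses only points from a finite subset of $D\cup O$ that is independent of $i$.

So for large $i$ we have $x_j=\iota_i(x_j')$ for unique points $x'_j$ in that finite set, and each edge with an end in $Z$ has the same value as its preimage in $K$. The same holds for an edge with two old ends, since $\alpha_i$ eventually preserves $d_n$ on the finite set. Thus $x_0',\dots,x_m'$ is a shortcut in $K$, contradicting (4).

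So $M\cup N_i$ is legal for large $i$. By Lemma 4.1, there is a solution $h$ that is injective on the $\iota_i$-images of the values of all terms in $\varphi(b,a)$. As $h$ commutes with $S$ and $s$, the map $h\iota_i$ carries the evaluation of $\varphi(b,a)$ into $M$. Hence $M\models\varphi(h\iota_ib,\alpha_ia)$, a contradiction. ∎

**Corollary 4.3.** *$T$ has quantifier elimination.*

*Proof.* Let $K\models T$ be countable and $K\models\exists x\,\varphi(x,a)$, with $\varphi$ quantifier-free. Apply Lemma 4.2 in setting (I), with $D$ the substructure generated by $a$. The coordinates of $a'$ are terms in $a$. So $a$ satisfies a quantifier-free formula that implies $\exists x\,\varphi$ modulo $T$. By compactness, $\exists x\,\varphi$ is equivalent to a finite disjunction of such formulas. ∎

### 4.5. The model companion

**Lemma 4.4.** *$T^*$ is model complete.*

*Proof.* If $sv=Sv$, then $v$ lies in a twisted orbit and $s_v=s$. Every $a\in X$ equals $\pi v$ for such a $v$, namely $v_a$. By (5), every $L_\sigma$-formula $\varphi(z_1,\dots,z_r)$ is therefore equivalent in $(M,s)$ to

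$$\exists v_1\dots v_r\Big[\bigwedge_j(\sigma v_j=Sv_j\wedge\pi v_j=z_j)\wedge Q_\varphi(v_1,\dots,v_r)=1\Big].\qquad∎$$

**Lemma 4.5.** *Let $\chi$ be a quantifier-free $L$-formula and $g$ a twist. If $(\chi,g)$ is not loopless, then $(M,s)\models\exists w\,(\chi(w)\wedge\sigma w=gw)$.*

*Proof.* Take $w$ and $\gamma$ with $M\models\chi(w)$ and $\gamma w=gw$. If $\gamma\ne1$, choose $\delta\in\Gamma$ with $\delta\gamma\delta^{-1}=s$. Then $\delta w$ satisfies $\chi$, and $s\delta w=\delta\gamma w=g\delta w$.

If $\gamma=1$, take a finite closed set $E$ of entries of $M$ that evaluates $\chi(w)$. Let $O$ be the union of the $S$-orbits of the points in $w$ and $E$. Put $Z=(\Gamma/\langle s\rangle)\times O$, with $\Gamma$ acting on the first factor and $S$ on the second. This is a finite union of static orbits.

Let $N$ consist of a copy of $E$ over each coset. The copies are legal, and no entry links a copy to another copy or to $X$. So $(Z,N,\emptyset)$ is a legal request. A solution sends the copy of $w$ over the coset $\langle s\rangle$ to a tuple $w'$ satisfying $\chi(w')$ and $sw'=w'=gw'$. ∎

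**Lemma 4.6.** *Every model of $T_\sigma$ embeds in a model of $T^*$.*

*Proof.* By compactness, it suffices to show that every existential sentence $\exists x\,\varphi(x)$ true in a countable $(K,\tau)\models T_\sigma$ is true in $(M,s)$.

Work in setting (II). Let $P$ be the set of points of $K$ with nontrivial stabilizer in $\Lambda$, and let $D$ be the $L$-substructure generated by $P$. Both are $\Lambda$-invariant, and $\Lambda$ acts freely outside $D$. Lemma 4.2 gives a quantifier-free $\theta$, true of a tuple $a'$ from $D$, such that it suffices to realize $\theta$ in $(M,s)$. If $a'$ is empty we are done.

Otherwise write $a'=\mathbf t(w)$, where $\mathbf t$ is a tuple of $L$-terms and $w$ is a tuple from $P$. Since $S$ has no finite cycles, each coordinate $u$ of $w$ satisfies $\tau^ku=S^lu$ for some $k\ge1$ and $l\in\mathbb Z$. Replace $u$ by the block $(u,\tau u,\dots,\tau^{k-1}u)$. We may then assume that $\tau w=gw$ for a twist $g$.

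In $\theta(\mathbf t(w))$, move each occurrence of $\sigma$ inward to the variables, and replace $\sigma w$ by $gw$. This gives a quantifier-free $L$-formula $\chi$ such that

$$T_\sigma\vdash\sigma w=gw\to\big(\chi(w)\leftrightarrow\theta(\mathbf t(w))\big).$$

In particular, $K\models\chi(w)$. If $(\chi,g)$ were loopless, (6) would give

$$C_{\chi,g}(w)\ne C_{\chi,g}(gw)=C_{\chi,g}(\tau w),$$

which is impossible because $\tau$ is an automorphism. So Lemma 4.5 gives $w'$ in $M$ with $\chi(w')$ and $sw'=gw'$. Then $\mathbf t(w')$ realizes $\theta$. ∎

By Lemmas 4.4 and 4.6, $T^*$ is the model companion of $T_\sigma$.

### 4.6. Instability

Any finite legal set of entries for the symbols $d_n$ and $Q_\varphi$, on an abstract finite set of points, is realized in $M$. To see this, make the points the base points of distinct new free orbits and take all $\Gamma$-translates of the entries. The translates are disjoint copies, so the request is legal and Lemma 4.1 applies. We use this with compactness three times.

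**Chains.** For finitely many points $a_i$ and finitely many $n$, the entries $d_n(a_i,a_j)=1$ for $i<j$ are legal. So the partial type $\{d_n(x,y)=1:n\ge3\}$ has an infinite chain. By (4), the formula $d_n(x,y)=1$ has no cycle of length less than $n$. Hence the type has no cycles, and $T$ has $\mathrm{SOP}_n$ for every $n\geq3$.

**$\mathrm{TP}_2$.** Fix $m$. Take points $a_{ij},b_{ij}$ for $i,j<m$, and a point $c_\eta$ for each function $\eta:m\to m$. Use the entries

$$d_3(a_{ij},b_{ij'})=3\quad(j\ne j'),\qquad d_3(a_{i\eta(i)},c_\eta)=d_3(c_\eta,b_{i\eta(i)})=1.$$

A shortcut would have the form $a_{i\eta(i)},c_\eta,b_{i'\eta(i')}$, but no value is assigned between such endpoints. So the entries are legal. The formulas

$$d_3(a_{ij},x)=1\wedge d_3(x,b_{ij})=1$$

are consistent along every choice $j=\eta(i)$. By (4), they are pairwise inconsistent within each row $i$. This is $\mathrm{TP}_2$.

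**$\mathrm{IP}_k$.** Legality places no restriction on a predicate $Q_\varphi$ of arity $k+1$. So $Q_\varphi(x,y_1,\dots,y_k)=1$ shatters arbitrarily large boxes $B_1\times\dots\times B_k$. This is $\mathrm{IP}_k$.

This completes the proof of Theorem D. ∎

## References

[BS] J. T. Baldwin and S. Shelah, *Model companions of $T_{\mathrm{Aut}}$ for stable $T$*, Notre Dame J. Formal Logic 42 (2001), no. 3; arXiv:math/0105136.

[BK1] Ö. Beyarslan and P. Kowalski, *PAC fields and difference fields with generic automorphisms*, arXiv:2609.40251 (2026).

[BK2] Ö. Beyarslan and P. Kowalski, *Melnikov residuals and stationary amalgamation in PAC fields*, arXiv:2611.21508 (2026).

[CH] G. Cherlin and E. Hrushovski, *Finite Structures with Few Types*, Annals of Mathematics Studies 152, Princeton University Press, 2003.

[CT] G. Conant and C. Terry, *Model theoretic properties of the Urysohn sphere*, Ann. Pure Appl. Logic 167 (2016); arXiv:1401.2132.

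[HNN] G. Higman, B. H. Neumann and H. Neumann, *Embedding theorems for groups*, J. London Math. Soc. 24 (1949), 247–254.

[K] H. Kikyo, *Model companions of theories with an automorphism*, J. Symbolic Logic 65 (2000), 1215–1222.

[KS] H. Kikyo and S. Shelah, *The strict order property and generic automorphisms*, J. Symbolic Logic 67 (2002), 214–216.

[S] S. Shelah, *Toward classifying unstable theories*, Ann. Pure Appl. Logic 80 (1996), 229–255.
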